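\documentclass[12pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm,esint}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\p}{\partial}
\newcommand{\e}{\varepsilon}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title{Regularity of critical points with free boundary}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider the critical points in $W^{1,2}$ of the two-phase functional
\[
J(u)=\int_\Omega|\nabla u|^2+\lambda_+\one_{\{u>0\}}+\lambda_-\one_{\{u<0\}}
\]
and of its multiphase and vectorial versions. No minimality, stability or continuity is assumed. We prove that they are locally Lipschitz in every dimension, which is optimal. For the two-phase problem this answers a question of Restrepo, whose estimate has a logarithmic loss. The first part of the proof also shows that two-valued maps which are stationary for the Dirichlet energy are H\"older continuous, in every dimension and codimension.
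\end{abstract}

\section{Introduction}

Let $\Omega\subset\R^n$ be open, with $n\ge2$, and let $\lambda_+$ and $\lambda_-$ be constants. Our subject is the interior regularity of the critical points of
\begin{equation}\label{J}
J(u)=\int_\Omega|\nabla u|^2+\lambda_+\one_{\{u>0\}}+\lambda_-\one_{\{u<0\}}.
\end{equation}

Minimizers of $J$ are locally Lipschitz. This is due to Alt and Caffarelli \cite{AC} for nonnegative functions, and to Alt, Caffarelli and Friedman \cite{ACF} for functions that change sign. David and Toro \cite{DT} extended the result to almost minimizers. Vector-valued minimizers were studied in \cite{CSY}, \cite{KL}, \cite{MTV} and, for very general energies, in \cite{DHN}.

Less is known without minimality. Solutions defined through domain variations were introduced by Weiss \cite{W}. Kriventsov and Weiss \cite{KW} showed that their free boundary is rectifiable in the one-phase case, taking a Lipschitz bound as a hypothesis. In the plane, De Philippis, Hirsch and Nahon \cite[Corollary 7]{DHN} deduced the Lipschitz bound from domain variations alone, when the volume term is $\one_{\{u\ne0\}}$. In all dimensions, Restrepo \cite{R} proved it for the one-phase problem. For a larger class, which contains the two-phase problem and allows a generalized phase variable, he obtained a $\sqrt{\log}$-Lipschitz estimate, and he left open whether two-phase solutions are Lipschitz.

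We shall work with the following definition. For $u=(u^1,\dots,u^m)\in W^{1,2}_\loc(\Omega;\R^m)$, set
\[
S(u)=|\nabla u|^2I-2\sum_{i=1}^m\nabla u^i\otimes\nabla u^i .
\]
Given $\chi\in L^\infty(\Omega)$, we call $(u,\chi)$ a \emph{critical pair} in $\Omega$ when
\begin{equation}\label{outer}
\int\nabla u^i\cdot\nabla(\varphi u^l)=0\quad\text{for }\varphi\in C_c^\infty(\Omega)\text{ and }1\le i,l\le m,
\end{equation}
and
\begin{equation}\label{inner}
\int\big(S(u)+\chi I\big):DX=0\quad\text{for }X\in C_c^\infty(\Omega;\R^n).
\end{equation}
If $m=1$ and $\chi=\lambda_+\one_{\{u>0\}}+\lambda_-\one_{\{u<0\}}$, these conditions say that the derivative of $J$ vanishes at $t=0$ along $(1+t\varphi)u$ and along $u\circ(\mathrm{id}+tX)^{-1}$. The vectorial problem corresponds to $\chi=\lambda\one_{\{u\ne0\}}$. In the multiphase problem $\chi=\sum_i\lambda_i\one_{\{u^i\ne0\}}$ and $u^iu^l=0$ for $i\ne l$, so that \eqref{outer} is automatic for $i\neq l$. We do not assume any relation between $\chi$ and $u$ other than \eqref{inner}, so relaxed phases are allowed too. Condition \eqref{outer} holds for every continuous $u\in W^{1,2}_\loc$ that is harmonic in $\{u\ne0\}$: test with $\varphi\,\mathrm{sign}(u^l)(|u^l|-\e)^+$ and let $\e$ tend to $0$.

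Our main result, Theorem \ref{main}, is that $u$ is locally Lipschitz for every critical pair, and that
\begin{equation}\label{lip}
\|\nabla u\|_{L^\infty(B(x,r))}^2\le C(n,m)\Big(\fint_{B(x,2r)}|\nabla u|^2+\|\chi\|_\infty\Big)
\end{equation}
when $\overline B(x,2r)\subset\Omega$. The example $|x_n|$ shows that $u$ need not be $C^1$. Neither condition can be dropped: $|\mathrm{Re}\,z^{1/2}|$ satisfies \eqref{outer} in the plane, and $x/|x|$ satisfies \eqref{inner} in $\R^3$ with $\chi=1$.

The plan of the proof comes from \cite{DT}. There one follows a scale invariant measure of the size of $u$ along shrinking balls. When it is large, an Alt--Caffarelli--Friedman bound shows that only one sign of $u$ matters. Then either the size does not grow at the next scale, or $u$ is in a special configuration that reproduces itself at all smaller scales. For almost minimizers the special configuration is the absence of a free boundary, and it is propagated by energy comparison with harmonic functions. For critical points there is no such comparison, and a different configuration appears, because $M|x_n|$ is critical for every $M$. We will show that it also reproduces itself.

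Two steps are needed to carry this out. The first is compactness. The functions $|u^i|$ are subharmonic, and their Laplacians behave like systems of repelling charges. The stress of such a system can be represented by a positive tensor, to which we apply Serre's compensated integrability \cite{S1} after projecting on hyperplanes. Tensors of this kind were used for Coulomb interactions in \cite{S2}, and projections are used in a similar way for varifolds in \cite{DP}. The second step is an improvement of flatness. As in \cite{DFS}, it leads to a linear transmission problem. Since we have no comparison principle, we assume flatness at both larger and smaller scales, and remove this assumption afterwards with a Liouville theorem. For viscosity solutions, an alternative between decay and flatness was used by De Silva and Savin \cite{DSS}.

Section 2 shows that the energy cannot concentrate, and Section 3 deduces H\"older continuity. For the solutions considered in \cite{R}, that paper already gives a better modulus than Section 3 does; we do not use its results. Section 4 classifies the limits that occur when the gradient is large. Section 5 contains the improvement of flatness, and Section 6 uses it to propagate flatness to all scales. We prove \eqref{lip} in Section 7. Section 8 gives two consequences, on the perimeter of the phases and on two-valued maps.

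We write $B_r=B(0,r)$. Unless otherwise stated, $C$ and $c$ are positive constants that depend only on $n$ and $m$. Critical pairs are preserved by rotations and by the scaling
\begin{equation}\label{scale}
\widetilde u(x)=\frac{u(y+rx)}{Mr},\qquad\widetilde\chi(x)=\frac{\chi(y+rx)}{M^2}.
\end{equation}

\section{The energy does not concentrate}

In this section and the next one we assume that $n\ge3$. The case $n=2$ follows, because our hypotheses are preserved when we add a variable on which nothing depends.

Call $(v,\chi)$ a \emph{subharmonic pair} if $v\in W^{1,2}_\loc(\Omega;\R^m)$, $\chi\in L^\infty(\Omega)$, each $\Delta v^i$ is a nonnegative measure, and \eqref{inner} holds for $v$.

\begin{lemma}\label{sub}
Let $w\in W^{1,2}_\loc(\Omega)$ satisfy $\int\nabla w\cdot\nabla(\varphi w)=0$ for all $\varphi\in C_c^\infty(\Omega)$. Then $w^2$ and $|w|$ are subharmonic, $w$ is locally bounded, and
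\begin{equation}\label{cacc}
\int\varphi^2|\nabla w|^2\le4\int w^2|\nabla\varphi|^2 .
\end{equation}
In particular, if $(u,\chi)$ is a critical pair and $v=(|u^1|,\dots,|u^m|)$, then $(v,\chi)$ is a subharmonic pair.
\end{lemma}

\begin{proof}
The hypothesis says that $\Delta w^2=2|\nabla w|^2$. Thus $w^2$ is subharmonic and locally bounded. Testing with $\varphi^2$ gives \eqref{cacc}. By mollification, the hypothesis extends to compactly supported $\varphi\in W^{1,2}\cap L^\infty$. Take $\varphi=\psi/w_\e$, where $w_\e=(w^2+\e^2)^{1/2}$ and $0\le\psi\in C_c^\infty(\Omega)$. We get
\[
\int\nabla w_\e\cdot\nabla\psi=-\int\psi\,\e^2w_\e^{-3}|\nabla w|^2\le0,
\]
so $|w|=\lim w_\e$ is subharmonic. The last statement holds because $S(v)=S(u)$ almost everywhere.
\end{proof}

\begin{theorem}\label{sob}
Let $(v,\chi)$ be a subharmonic pair in $B_3$, with $\int_{B_3}|\nabla v|^2\le1$ and $|\chi|\le1$. Then $\|\nabla v\|_{H^\sigma(B_{1/2})}\le C$, where $\sigma=1/(4n)$.
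\end{theorem}

We shall use the following inequality of Serre \cite[Theorem 2.3]{S1}. If $d\ge2$ and $A$ is a smooth, compactly supported field of positive semidefinite symmetric $d\times d$ matrices on $\R^d$, then
\begin{equation}\label{serre}
\int_{\R^d}(\det A)^{\frac1{d-1}}\le C(d)\Big(\int_{\R^d}|\dv A|\Big)^{\frac d{d-1}} .
\end{equation}

The tensor $S(v)$ is not positive, so we first replace it. Let $\Gamma$ be the fundamental solution of $\Delta$, so that $\nabla\Gamma(x)=c_nx|x|^{-n}$ with $c_n=|\p B_1|^{-1}$. Let $\nu\ge0$ be a compactly supported measure, and set $U=\Gamma*\nu$. We say that $\nu$ has finite energy if $\iint|x-y|^{2-n}d\nu\,d\nu<\infty$, or equivalently if $\nabla U\in L^2(\R^n)$. In this case
\[
P_\nu=c_n\iint\!\!\int_0^1\frac{(x-y)\otimes(x-y)}{|x-y|^n}\,\delta_{y+s(x-y)}\,ds\,d\nu(x)\,d\nu(y)
\]
is a finite measure with values in the positive semidefinite matrices.

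\begin{lemma}\label{kernel}
Let $\nu$ have finite energy. For every smooth vector field $X$ with bounded derivative,
\begin{equation}\label{PS}
\int DX:dP_\nu=\int_{\R^n}S(U):DX .
\end{equation}
If in addition $\nu$ is carried by a cube $Q$ of side $r$, there is an index $l\in\{1,\dots,n\}$ such that
\begin{equation}\label{low}
P_\nu(\R^n)\zeta\cdot\zeta\ge c\,\nu(Q)^2r^{2-n}|\zeta|^2\quad\text{for all }\zeta\perp e_l .
\end{equation}
\end{lemma}

\begin{proof}
The left side of \eqref{PS} is
\begin{equation}\label{dbl}
c_n\iint\frac{(X(x)-X(y))\cdot(x-y)}{|x-y|^n}\,d\nu(x)\,d\nu(y).
\end{equation}
When $\nu$ is smooth, this equals $2\int X\cdot\nabla U\,d\nu$ by symmetry. So does the right side, because $\dv S(U)=-2\Delta U\,\nabla U$ and $|S(U)|=O(|x|^{2-2n})$ at infinity. In general, convolve $\nu$ with a radial approximate identity. Then $\nabla U$ converges in $L^2$. The kernel in \eqref{dbl} is continuous off the diagonal, which is $\nu\otimes\nu$-null. Its mollifications are at most $\|DX\|_\infty|x-y|^{2-n}$, since $|x|^{2-n}$ is superharmonic. Thus \eqref{PS} follows by dominated convergence.

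Linear fields $X$ in \eqref{PS} give $\Pi:=P_\nu(\R^n)=\int S(U)$. Let $0\le\pi_1\le\dots\le\pi_n$ be the eigenvalues of $\Pi$, with orthonormal eigenvectors $f_1,\dots,f_n$. Then
\[
\pi_1+\pi_2=2\int|\nabla U|^2-(f_1\cdot\nabla U)^2-(f_2\cdot\nabla U)^2\ge2\int(f_3\cdot\nabla U)^2 .
\]
Pick $z\in Q$. On $B(z+4\sqrt n\,rf_3,r)$ we have $f_3\cdot\nabla U\ge c\nu(Q)r^{1-n}$. Hence $\pi_2\ge c\nu(Q)^2r^{2-n}$. Choose $l$ with $(f_1\cdot e_l)^2\ge1/n$. For $\zeta\perp e_l$,
\[
\Pi\zeta\cdot\zeta\ge\pi_2\big(|\zeta|^2-(\zeta\cdot f_1)^2\big)\ge\pi_2|\zeta|^2/n,
\]
which is \eqref{low}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{sob}]
Fix $\eta\in C_c^\infty(B_2)$ with $0\le\eta\le1$ and $\eta=1$ on $B_1$. Set $\nu_i=\eta\Delta v^i$ and $U_i=\Gamma*\nu_i$. Since $\nu_i=\dv(\eta\nabla v^i)-\nabla\eta\cdot\nabla v^i$, we have
\begin{equation}\label{mass}
\nu_i(\R^n)+\|\nabla U_i\|_{L^2(\R^n)}\le C .
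\end{equation}
Consider the positive semidefinite, compactly supported measure
\[
A=\sum_iP_{\nu_i}+\eta^2(1+\chi)I\,dx .
\]
We claim that for smooth bounded $X$ with bounded derivative,
\begin{equation}\label{divA}
\Big|\int DX:dA\Big|\le C\|X\|_\infty .
\end{equation}

Let $w$ be a mollification of $v^i$. Set $U=\Gamma*(\eta\Delta w)$ and $g=\nabla U-\eta\nabla w$. Then $\|g\|_{L^2(\R^n)}\le C$, and
\[
\Delta g_j=\p_j\eta\,\Delta w-2\nabla\eta\cdot\nabla\p_jw-\Delta\eta\,\p_jw
\]
is bounded in $H^{-1}(\R^n)$. Hence $\|g\|_{W^{1,2}(\R^n)}\le C$. Because $\Delta w\ge0$,
\begin{align*}
\Big|\int S(U):DX-\int S(w):D(\eta^2X)\Big|&=2\Big|\int X\cdot g\,\eta\Delta w\Big|\le2\|X\|_\infty\int\eta|g|\Delta w\\
&=-2\|X\|_\infty\int\nabla(\eta|g|)\cdot\nabla w\le C\|X\|_\infty .
\end{align*}
Let $w$ tend to $v^i$ in $W^{1,2}(B_2)$, so that $\nabla U$ tends to $\nabla U_i$ in $L^2$. Sum over $i$, and use \eqref{PS} and \eqref{inner}. Up to an error of at most $C\|X\|_\infty$, we find that $\int DX:dA$ is
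\[
-\int\chi\dv(\eta^2X)+\int\eta^2(1+\chi)\dv X=-\int(1+\chi)X\cdot\nabla\eta^2 .
\]
This proves \eqref{divA}.

For $1\le l\le n$, delete the $l$-th row and column of $A$, and push the result forward by the orthogonal projection onto $e_l^\perp$. This gives a positive semidefinite measure $A_l$ on $\R^{n-1}$. By \eqref{divA}, applied to fields that are orthogonal to $e_l$ and independent of $x_l$, the mass of $\dv A_l$ is at most $C$. Let $0<r\le1$, and let $\phi_r$ be a smooth compactly supported probability density on $\R^{n-1}$ with $\phi_r\ge cr^{1-n}$ on the ball of radius $\sqrt n\,r$. By \eqref{serre},
\begin{equation}\label{det}
\int_{\R^{n-1}}\det(A_l*\phi_r)^{\frac1{n-2}}\le C .
\end{equation}

Fix $i$ and write $\nu=\nu_i$. Cut $\R^n$ into a grid of half-open cubes $Q$ of side $r$. To each $Q$ assign an index $l(Q)$ for which \eqref{low} holds for $\nu|_Q$. We have $A\ge\sum_QP_{\nu|_Q}$, and $P_{\nu|_Q}$ is carried by $Q$. Therefore, on the base of each column of cubes parallel to $e_l$,
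\[
A_l*\phi_r\ge c\,r^{3-2n}\sum\nu(Q)^2\,I,
\]
where we sum over the cubes of the column with $l(Q)=l$. Set $q=\frac{n-1}{n-2}>1$. We insert this bound in \eqref{det}, use $(\sum t_Q)^q\ge\sum t_Q^q$, and add over the columns and over $l$. The result is
\[
r^{n-1+(3-2n)q}\sum_Q\nu(Q)^{2q}\le C .
\]
With $\theta_Q=r^{2-n}\nu(Q)$, this reads $\sum_Q\nu(Q)\theta_Q^{n/(n-2)}\le Cr^{1/(n-2)}$. By H\"older's inequality and \eqref{mass}, $\sum_Q\nu(Q)\theta_Q\le Cr^{1/n}$. Consequently
\[
\nu\otimes\nu\big(\{|x-y|<r\}\big)\le3^n\sum_Q\nu(Q)^2\le Cr^{n-2+\frac1n}.
\]
A sum over dyadic $r$ gives $\iint|x-y|^{2-n-2\sigma}d\nu\,d\nu\le C$. By Plancherel's formula this integral is a constant multiple of $\|\nabla U_i\|_{\dot H^\sigma}^2$. Finally, $v^i-U_i$ is harmonic in $B_1$, and its gradient is bounded in $L^2(B_1)$. The theorem follows.
\end{proof}

\section{Critical points are continuous}

Set $E(x,r)=r^{2-n}\int_{B(x,r)}|\nabla v|^2$. When $\chi=0$, radial fields in \eqref{inner} give the classical monotonicity formula
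\begin{equation}\label{mono}
\p_rE(x,r)=2r^{2-n}\int_{\p B(x,r)}|\p_rv|^2\quad\text{for almost every }r .
\end{equation}

\begin{theorem}\label{hold}
There is $\alpha=\alpha(n,m)>0$ such that, if $(v,\chi)$ is a subharmonic pair in $\Omega$ and $\overline B(x,r)\subset\Omega$, then for $0<s\le r$
\begin{equation}\label{morrey}
\fint_{B(x,s)}|\nabla v|^2\le C\Big(\frac rs\Big)^{2-2\alpha}\Big(\fint_{B(x,r)}|\nabla v|^2+\|\chi\|_\infty\Big).
\end{equation}
\end{theorem}

\begin{proof}
By iteration, it suffices to find $\theta\in(1/2,1)$ and $C$ such that
\[
E(x,r/4)\le\theta E(x,r)+Cr^2\|\chi\|_\infty .
\]
Suppose this fails with $\theta=1-1/k$ and $C=k$, for every large $k$. After scaling and subtracting constants, we get subharmonic pairs $(v_k,\chi_k)$ in $B_1$ such that $v_k$ has mean zero, $E_k(0,1)=1$, $\liminf E_k(0,1/4)\ge1$, and $\|\chi_k\|_\infty\to0$.

By Theorem \ref{sob} and Rellich's theorem, a subsequence converges strongly in $W^{1,2}_\loc(B_1)$. The limit $(v,0)$ is a subharmonic pair with $E(0,1/4)\ge1\ge E(0,1)$. By \eqref{mono} both numbers equal $1$, and $\p_rv=0$ on the annulus $B_1\setminus\overline B_{1/4}$.

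Let $\psi\ge0$ be a radial test function in this annulus. Then $\int\nabla v^i\cdot\nabla\psi=0$, so the nonnegative measure $\Delta v^i$ vanishes there. It follows that $\int\psi|\nabla v^i|^2=-\int v^i\nabla v^i\cdot\nabla\psi=0$. Thus $\nabla v=0$ on the annulus, and $E(0,1)=4^{2-n}E(0,1/4)<1$. This is a contradiction.
\end{proof}

\begin{corollary}\label{cont}
Let $(u,\chi)$ be a critical pair. Then $u$ is locally H\"older continuous. If $\overline B(x_0,2r)\subset\Omega$ and $x,y\in B(x_0,r)$, then
\begin{equation}\label{holder}
|u(x)-u(y)|\le Cr^{1-\alpha}|x-y|^\alpha\Big(\fint_{B(x_0,2r)}|\nabla u|^2+\|\chi\|_\infty\Big)^{1/2}.
\end{equation}
In the open set $\{u\ne0\}$, $u$ is harmonic and $\chi$ is locally constant.
\end{corollary}

\begin{proof}
Apply Theorem \ref{hold} to the function $v$ of Lemma \ref{sub}. Since $|\nabla v|=|\nabla u|$, Morrey's lemma gives \eqref{holder}. If $\psi$ is a test function supported in $\{u^l\ne0\}$, we may take $\varphi=\psi/u^l$ in \eqref{outer}, by the approximation used in Lemma \ref{sub}. So every $u^i$ is harmonic in $\{u\ne0\}$. There $\dv S(u)=0$, and \eqref{inner} gives $\nabla\chi=0$.
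\end{proof}

From now on $u$ is the continuous representative, and $Z=\{u=0\}$.

\section{Limits of critical points}

\begin{lemma}\label{comp}
Let $(u_k,\chi_k)$ be critical pairs in $\Omega$, bounded in $L^2_\loc\times L^\infty$. Along a subsequence, $u_k$ converges locally uniformly and strongly in $W^{1,2}_\loc$, $\chi_k$ converges weakly$^*$, and the limit is a critical pair.
\end{lemma}

\begin{proof}
By \eqref{cacc} and \eqref{holder}, a subsequence converges to some $u$, locally uniformly and weakly in $W^{1,2}_\loc$. By Theorem \ref{sob}, $|u_k^i|$ tends to $|u^i|$ strongly in $W^{1,2}_\loc$. Hence the local $L^2$ norms of $\nabla u_k$ converge to those of $\nabla u$, and the convergence of $u_k$ is strong. Now \eqref{outer} and \eqref{inner} pass to the limit.
\end{proof}

When $M$ tends to infinity in \eqref{scale}, the limits have $\chi=0$. Some of them are of the form
\begin{equation}\label{fold}
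p(x)=a\,(x\cdot e)^++b\,(x\cdot e)^-,\qquad a,b\in\R^m,\quad|e|=1,
\end{equation}
where $t^\pm=\max(\pm t,0)$. We call any such function a \emph{fold}, with slopes $a$ and $b$ and crease $e^\perp$.

We use Almgren's frequency \cite{Al}. Let $(u,0)$ be a critical pair in $B(y,R)$, with $u\not\equiv0$. Define $E$ as before, with $u$ in place of $v$, and set
\[
H(y,r)=r^{1-n}\int_{\p B(y,r)}|u|^2,\qquad N(y,r)=\frac{E(y,r)}{H(y,r)} .
\]
By \eqref{outer}, $E=r^{2-n}\int_{\p B(y,r)}u\cdot\p_ru$ for almost every $r$. Together with \eqref{mono} this yields, as long as $H>0$,
\begin{equation}\label{freq}
r\,\p_r\log H=2N,\qquad
\p_rN=\frac{2r^{3-2n}}{H^2}\Big(\int|u|^2\int|\p_ru|^2-\Big(\int u\cdot\p_ru\Big)^2\Big)\ge0,
\end{equation}
with integrals over $\p B(y,r)$. It follows that $H>0$ for all $r\in(0,R)$. If $N(y,\cdot)$ equals a constant $\gamma$ on $(0,r)$, then $u$ is homogeneous of degree $\gamma$ about $y$ in $B(y,r)$.

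By \eqref{freq} and Lemma \ref{comp}, a subsequence of $H(y,r)^{-1/2}u(y+r\,\cdot)$ converges as $r\to0$. The limit, which we call a blow-up, is nonzero, critical in $\R^n$ with $\chi=0$, and homogeneous of degree $N(y,0+)$. It vanishes at the origin if $u(y)=0$. The next lemma is a dimension reduction of the kind used for segregated states; see \cite{TT}.

\begin{lemma}\label{class}
Let $(u,0)$ be a critical pair in $B_R$, with $u\not\equiv0$ and $u(0)=0$. Then $N(0,r)\ge1$ for $0<r<R$. If $N(0,r)=1$, then $u$ coincides in $B_r$ with a linear map or with a fold such that $|a|=|b|$. In particular, if $R=\infty$ and $|u(x)|\le C(1+|x|)$, then $u$ is of one of these two types.
\end{lemma}

\begin{proof}
By taking a blow-up and using \eqref{freq}, we reduce to the following claim. If $u\not\equiv0$ is critical in $\R^n$ with $\chi=0$, vanishes at $0$, and is homogeneous of degree $\gamma\le1$, then $\gamma=1$ and $u$ is of one of the two types. We prove it by induction on $n\ge1$.

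If $n=1$, then $u$ is affine where it does not vanish, so it is linear on each half-line. Also $|u'|$ is constant by \eqref{inner}. Let $n\ge2$. If $0$ is the only zero of $u$, this point is removable, so $u$ is harmonic and hence linear. Otherwise let $z\ne0$ be a zero. Since $|u(x)|\le C|x|^\gamma$, \eqref{freq} gives $N(z,r)\le\gamma$ for all $r$. The identity $x\cdot\nabla u=\gamma u$ shows that a blow-up at $z$ is invariant in the direction of $z$. It is therefore a critical point in $n-1$ variables, and its degree is $1$ by induction. Thus $\gamma=1$ and $N(z,\cdot)\equiv1$. Now $u$ is homogeneous of degree $1$ about both $0$ and $z$, so $z\cdot\nabla u=0$, and the induction hypothesis applies to $u$ itself.
\end{proof}

\section{First estimates near a fold}

Fix a unit vector $\xi\in\R^m$. For $y\in Z$ and $\overline B(y,r)\subset\Omega$, set
\begin{align*}
\beta(y,r)&=\min_{p\text{ a fold}}\ \frac1r\sup_{x\in B(y,r)}|u(x)-p(x-y)|,\\
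d(y,r)&=\min_{|e|=1}\ \frac1r\sup_{x\in B(y,r)}\big|u(x)-\xi\,|(x-y)\cdot e|\big| .
\end{align*}
Let $p_{y,r}$ be a fold that realizes $\beta(y,r)$, and write $\|p\|=\sup_{B_1}|p|$. By homogeneity,
\begin{equation}\label{chain}
\|p_{y,s}-p_{y,r}\|\le\beta(y,s)+2\beta(y,r)\quad\text{for }r/2\le s\le r .
\end{equation}
The number $d$ keeps the folds from degenerating. Suppose that $d(y,r)\le1/10$ and $\beta(y,r)\le1/40$. Then $\|p_{y,r}-\xi|x\cdot e'|\|\le1/8$ for some unit vector $e'$. Let $e^\perp$ be the crease of $p_{y,r}$. Evaluating on $e^\perp$ gives $|e\cdot e'|\ge63/64$. Evaluating at $\pm e$ then shows that the slopes satisfy
\begin{equation}\label{slopes}
|a-\xi|\le1/4\quad\text{and}\quad|b-\xi|\le1/4 .
\end{equation}

\begin{lemma}\label{three}
There are $L\ge2$ and $\delta_0\in(0,1/40)$, depending only on $n$ and $m$, with the following property. Let $(u,\chi)$ be a critical pair in $B_{2L}$, with $u(0)=0$ and $d(0,1)\le1/10$. Let $0<\e\le\delta_0$, and suppose that
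\begin{equation}\label{hyp}
\beta(y,\rho)\le\e\quad\text{for }y\in Z\cap B_L\text{ and }L^{-1}\le\rho\le L .
\end{equation}
Then $\beta(0,1)\le\e/2$.
\end{lemma}

\begin{proof}
Otherwise there are counterexamples with $L=k\to\infty$ and $\e\le L^{-2}$. We mostly omit the index $k$, and pass to subsequences freely. Write $x=(x',x_n)$, and rotate so that $p=p_{0,1}$ is $a_kx_n^++b_kx_n^-$. By \eqref{slopes} we may assume that $a_k\to a$ and $b_k\to b$. Below, $R\ge1$ is any fixed number, and $k$ is large depending on $R$.

We first describe $u$ near the hyperplane $\{x_n=0\}$. By \eqref{chain} and \eqref{hyp}, $\|p_{0,R}-p\|\le C\e(1+\log R)$. Hence
\begin{equation}\label{growth}
|u-p|\le C\e R^{3/2}\quad\text{on }B_R .
\end{equation}
Since $|p(x)|\ge\frac34|x_n|$, every $y\in Z\cap B_{4R}$ has $|y_n|\le C_R\e$. For such $y$ we get $\|p_{y,1}-p\|\le C_R\e$. Then \eqref{chain} gives $\|p_{y,\rho}-p\|\le C_R\e(1+|\log\rho|)$, and so
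\begin{equation}\label{near0}
|u-p(\cdot-y)|\le C_R\,\e\rho^{1/2}\quad\text{on }B(y,\rho),\qquad L^{-1}\le\rho\le1 .
\end{equation}

Let $|x'|\le2R$ and $s\le1$. The mean of $p$ on $B((x',0),s)$ is $cs(a_k+b_k)$, its value at the center is $0$, and $|a_k+b_k|\ge3/2$. If this ball does not meet $Z$, then $u$ is harmonic in it, and \eqref{growth} forces $s\le C_R\e$. Thus a point of $Z$ nearest to $(x',0)$ lies at distance at most $C_R\e$. Denote its last coordinate by $\e g_k(x')$. Then $|g_k(x')|\le C_R$ and $g_k(0)=0$. Since $\e\le L^{-2}$, \eqref{near0} gives
\begin{equation}\label{near}
|u-p(\cdot-\e g_k(x')e_n)|\le C_R\,\e\rho^{1/2}\quad\text{on }B((x',0),\rho),\qquad L^{-1}\le\rho\le1/2 .
\end{equation}

Set $w_k=(u-p)/\e$. By \eqref{growth}, these functions converge, smoothly on compact subsets of $\{\pm x_n>0\}$, to harmonic functions $w^\pm$ with $|w^\pm(x)|\le C(1+|x|)^{3/2}$. For $L^{-1}\le t\le1/4$, \eqref{near} says that
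\begin{equation}\label{bv}
\begin{aligned}
|w_k+a_kg_k(x')|&\le C_Rt^{1/2}&&\text{on }B((x',t),t/2),\\
|w_k-b_kg_k(x')|&\le C_Rt^{1/2}&&\text{on }B((x',-t),t/2).
\end{aligned}
\end{equation}
As $w_k$ is harmonic in these balls,
\begin{equation}\label{grad}
|\nabla w_k(x',\pm t)|\le C_Rt^{-1/2}\quad\text{for }L^{-1}\le t\le1/4 .
\end{equation}
Hence $w^\pm$ are continuous up to $\{x_n=0\}$. By \eqref{bv}, $g_k$ converges locally uniformly to a function $g$, with
\begin{equation}\label{trace}
w^+(x',0)=-a\,g(x'),\qquad w^-(x',0)=b\,g(x') .
\end{equation}

Next we look for a relation between the normal derivatives. Let $\varphi(x')$ be a test function supported in $\{|x'|<R\}$, let $0<t\le1/4$, and set
\[
I_k(t)=\sum_{j<n}\int_{\{|x_n|<t\}}\p_nu\cdot\p_ju\ \p_j\varphi .
\]
We claim that
\begin{equation}\label{layer}
\limsup_{k\to\infty}\e^{-1}|I_k(t)|\le Ct^{1/2},
\end{equation}
where for the rest of this proof $C$ may depend on $R$ and $\varphi$. Put $\rho=L^{-1}$, and let $\psi(x_n)$ be a standard cut-off that equals $1$ for $|x_n|\le\rho$ and $0$ for $|x_n|\ge2\rho$. By \eqref{grad}, we have $|\p_nu|\le C$ and $|\p_ju|\le C\e|x_n|^{-1/2}$ for $j<n$ and $\rho\le|x_n|\le t$. So the part of $I_k(t)$ with the weight $1-\psi$ is at most $C\e t^{1/2}$.

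For the other part, write $\psi\,\p_j\varphi$ as a sum of at most $C\rho^{1-n}$ smooth functions $\zeta$, each supported in a ball $B=B((x',0),3\rho)$, with $|\zeta|+\rho|\nabla\zeta|\le C$. Fix one of them, and set $p_0=p(\cdot-\e g_k(x')e_n)$ and $z=u-p_0$. By \eqref{near},
\[
|z|\le h:=C\e\rho^{1/2}\quad\text{on }B((x',0),10\rho),
\]
and $h/\rho\to0$. If $x\in B$ lies at distance $s\ge4h$ from $\{p_0=0\}$, then $u$ has no zero in $B(x,s/2)$. So $z$ is harmonic there, and $|\nabla z(x)|\le Ch/s$. The rest of $B$ is covered by $C(\rho/h)^{n-1}$ balls of radius $h$, on whose doubles $|u|\le Ch$, and there we use \eqref{cacc}. Altogether $\int_B|\nabla z|^2\le Ch\rho^{n-1}$. Since $p_0$ depends only on $x_n$,
\[
\Big|\int\zeta\,\p_nu\cdot\p_ju\Big|=\Big|-\int\p_j\zeta\ \p_np_0\cdot z+\int\zeta\,\p_nz\cdot\p_jz\Big|\le Ch\rho^{n-1}.
\]
The sum over all $\zeta$ is at most $Ch=o(\e)$, and \eqref{layer} follows.

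By Corollary \ref{cont}, $\chi$ equals a constant $\chi_k^\pm$ on $B_{4R}\cap\{\pm x_n>C_R\e\}$. Apply \eqref{inner} to $X=\varphi(x')\psi_0(x_n)e_n$, and let $\psi_0$ tend to $\one_{(-t,t)}$. With $T=|\nabla u|^2-2|\p_nu|^2+\chi$, this gives
\[
\int\varphi(x')\big(T(x',-t)-T(x',t)\big)dx'=2I_k(t).
\]
For fixed $t$, the difference in this integral is
\[
2\e\big(\gamma_k+a_k\cdot\p_nw_k(x',t)+b_k\cdot\p_nw_k(x',-t)\big)+O(\e^2),
\]
where $2\e\gamma_k=|a_k|^2-|b_k|^2+\chi_k^--\chi_k^+$. Choosing one $\varphi$ with $\int\varphi\ne0$, we see from \eqref{layer} that $\gamma_k$ is bounded. Let $\gamma$ be its limit, and define, for $t>0$,
\[
W(x',t)=a\cdot w^+(x',t)-b\cdot w^-(x',-t)+\gamma t .
\]
This function is harmonic and continuous up to $t=0$. By \eqref{layer}, $\int\varphi\,\p_tW(x',t)\,dx'$ tends to $0$ with $t$, for every $\varphi$. Thus its mollifications in $x'$, which are smooth up to $t=0$, satisfy the Neumann condition. It follows that the even reflection of $W$ is harmonic in $\R^n$. It grows less than quadratically, so it is affine.

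By \eqref{trace}, $W(x',0)=-(|a|^2+|b|^2)g(x')$. Therefore $g(x')=\tau\cdot x'$ for some $\tau\in\R^{n-1}$. Odd reflection and Liouville's theorem now give $a',b'\in\R^m$ such that
\[
w^+=-a\,\tau\cdot x'+a'x_n,\qquad w^-=b\,\tau\cdot x'-b'x_n .
\]
Consider the fold
\[
\widetilde p(x)=(a_k+\e a')(x_n-\e\tau\cdot x')^++(b_k+\e b')(x_n-\e\tau\cdot x')^- .
\]
For fixed $t$, we have $u-\widetilde p=o(\e)$ uniformly on $B_1\cap\{|x_n|\ge t\}$, because $w_k\to w^\pm$. On $B_1\cap\{|x_n|<t\}$, \eqref{near} and the convergence of $g_k$ give $|u-\widetilde p|\le C\e t^{1/2}+o(\e)$. If $t$ is small and $k$ is large, then $\beta(0,1)\le\e/2$. This contradiction proves the lemma.
\end{proof}

Let $\delta\in(0,\delta_0]$; it will be chosen in the next section. We call $(y,r)$ \emph{good} if $\beta(y,r)\le\delta$ and $d(y,r)\le1/10$. In this case $|u|\le2r$ on $B(y,r)$.

\begin{lemma}\label{iter}
Let $(u,\chi)$ be a critical pair in $B_1$. Let $y_0\in Z$, $r>0$ and an integer $j\ge0$ be given, and set $R_j=L+\dots+L^j\le2L^j$, with $R_0=0$. Suppose that $|y_0|+R_jr<1/2$ and $L^jr\le1/8$. Suppose also that $(y,\rho)$ is good whenever $y\in Z$, $|y-y_0|\le R_jr$ and $L^{-j}r\le\rho\le L^jr$. Then $\beta(y_0,r)\le2^{-j}\delta$.
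\end{lemma}

\begin{proof}
The case $j=0$ holds by definition. Let $j\ge1$. Since $R_j=L+LR_{j-1}$, the statement for $j-1$ applies to each $(y,\rho)$ with $y\in Z\cap B(y_0,Lr)$ and $r/L\le\rho\le Lr$. We conclude with Lemma \ref{three}, rescaled to $B(y_0,2Lr)$, and $\e=2^{1-j}\delta$.
\end{proof}

\section{Folds persist at all scales}

\begin{theorem}\label{persist}
There is $\e_0=\e_0(n,m)>0$ such that the following holds. Let $(u,\chi)$ be a critical pair in $B_1$, with $|\chi|\le\e_0$ and $\big|u-\xi|x_n|\big|\le\e_0$ on $B_1$. Then $|u|\le2r$ on $B(y,r)$, for all $y\in Z\cap B_{1/4}$ and $0<r\le1/8$.
\end{theorem}

\begin{proof}
We show that all these pairs $(y,r)$ are good, if $\delta$ is small enough. Suppose instead that we have counterexamples with $\e_0\to0$. For $y\in Z\cap B_{1/2}$, let $\ell(y)$ be the supremum of the $r\le1/8$ for which $(y,r)$ is not good, with $\ell(y)=0$ if there is none. Since $|y_n|\le\e_0$,
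\begin{equation}\label{top}
\beta(y,r)\le d(y,r)\le2\e_0/r .
\end{equation}
Hence $\sup\ell\le2\e_0/\delta$, which tends to $0$.

We first select a center. Start from a point $y_0\in Z\cap B_{1/4}$ with $\ell(y_0)>0$. Whenever some $y\in Z\cap B_{1/2}$ has $\ell(y)>4\ell(y_0)+|y-y_0|^2$, replace $y_0$ by $y$. Each move multiplies $\ell(y_0)$ by at least $4$, so the process stops, and the total displacement is at most $2(\sup\ell)^{1/2}$. We end with $y_0\in Z\cap B_{3/8}$ such that $\ell_0=\ell(y_0)>0$ and
\begin{equation}\label{select}
\ell(y)\le4\ell_0+|y-y_0|^2\quad\text{for }y\in Z\cap B_{1/2}.
\end{equation}

Let $\ell_0<r\le1/8$, and set $t=\min\big(\frac r{16\ell_0},\frac1{16r}\big)$. If $t\ge1$, let $j$ be the largest integer with $L^{3j}\le t$. Then $2L^jr\le1/8$ and $4\ell_0+4L^{2j}r^2<L^{-j}r$. By \eqref{select}, Lemma \ref{iter} applies, and gives $\beta(y_0,r)\le2\delta t^{-\kappa}$ with $\kappa=\frac{\log2}{3\log L}$. If $t<1$ the same bound holds, because $(y_0,r)$ is good. Thus
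\begin{equation}\label{twosided}
\beta(y_0,r)\le2\delta\Big(\Big(\frac{16\ell_0}r\Big)^\kappa+(16r)^\kappa\Big)\quad\text{for }\ell_0<r\le1/8 .
\end{equation}

Consider the radii $2^i\ell_0$, $i\ge1$, up to the one that lies in $(1/16,1/8]$. The sum of \eqref{twosided} over them is at most $C\delta$, where $C$ depends neither on $\ell_0$ nor on $\delta$. We add the inequalities \eqref{chain} and use \eqref{top} at the last radius. This yields
\[
d(y_0,2\ell_0)\le C_1\delta+32\e_0,\qquad C_1=C_1(n,m).
\]
We now fix $\delta\le\delta_0$ so that $C_1\delta\le1/40$. Then $d(y_0,2\ell_0)\le1/20$ for $\e_0$ small.

Set $\widetilde u(x)=\ell_0^{-1}u(y_0+\ell_0x)$. Since $(y_0,r)$ is good for $\ell_0<r\le1/8$, we have $|\widetilde u(x)|\le2\max(1,|x|)$ on balls that exhaust $\R^n$. By Lemma \ref{comp}, a subsequence converges to a critical pair $(u_\infty,0)$ with linear growth and $u_\infty(0)=0$. Moreover $\big|u_\infty-\xi|x\cdot e|\big|\le1/10$ on $B_2$, for some unit vector $e$. In particular $u_\infty$ is neither zero nor linear. By Lemma \ref{class} it is a fold, and by homogeneity $\|u_\infty-\xi|x\cdot e|\|\le1/20$.

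The convergence is uniform on $B_1$. Hence, far enough along the sequence, $(y_0,r)$ is good for every $r\in[\ell_0/2,\ell_0]$. This contradicts the definition of $\ell_0$.
\end{proof}

\section{Critical points are locally Lipschitz}

\begin{theorem}\label{main}
Let $(u,\chi)$ be a critical pair in $\Omega$. Then $u$ is locally Lipschitz in $\Omega$, and \eqref{lip} holds whenever $\overline B(x,2r)\subset\Omega$.
\end{theorem}

By scaling and covering, we may assume that $\Omega=B_8$, $\int_{B_8}|\nabla u|^2\le1$ and $|\chi|\le1$, and we need to bound $|\nabla u|$ on $B_{1/4}$. This is immediate if $u$ is harmonic in $B_1$. So we also assume that $Z$ meets $B_1$. Then $|u|\le C$ on $B_4$, by \eqref{holder}.

Let $y\in Z\cap B_2$, and let $\zeta\in\R^m$ be a unit vector. The functions $f_\pm=(\zeta\cdot u)^\pm$ are continuous, lie in $W^{1,2}$, and are harmonic where they are positive. They are therefore subharmonic. They vanish at $y$, and $f_+f_-=0$. For such functions, the theorem of Alt, Caffarelli and Friedman (\cite{ACF}; see also \cite[Chapter 12]{CS}) says that
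\[
\Phi(r)=\frac1{r^4}\int_{B(y,r)}\frac{|\nabla f_+|^2}{|x-y|^{n-2}}\int_{B(y,r)}\frac{|\nabla f_-|^2}{|x-y|^{n-2}}
\]
is nondecreasing, and that $\Phi(1)\le C\sup_{B(y,2)}|u|^4$. Consequently
\begin{equation}\label{acf}
\fint_{B(y,r)}|\nabla(\zeta\cdot u)^+|^2\ \fint_{B(y,r)}|\nabla(\zeta\cdot u)^-|^2\le C\quad\text{for }0<r\le1 .
\end{equation}

We measure the size of $u$ by
\[
\omega(y,r)=\frac1r\Big(\fint_{\p B(y,r)}|u|^2\Big)^{1/2}.
\]
Since $|u|^2$ is subharmonic,
\begin{equation}\label{triv}
\omega(y,s)\le\frac rs\,\omega(y,r)\quad\text{for }s\le r .
\end{equation}
The next lemma plays the role of Lemmas 4.4 and 8.1 in \cite{DT}.

\begin{lemma}\label{dich}
There is $K=K(n,m)$ such that, under the assumptions above, the following holds. If $y\in Z\cap B_2$, $0<r\le1$ and $\omega(y,r)\ge K$, then either
\begin{equation}\label{alt1}
\omega(y,r/2)\le\omega(y,r),
\end{equation}
or
\begin{equation}\label{alt2}
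\omega(y,s)\le16\sqrt n\ \omega(y,r)\quad\text{for all }0<s\le r .
\end{equation}
\end{lemma}

\begin{proof}
Take a sequence of pairs, points and radii for which $\omega(y,r)\to\infty$ and both alternatives fail. Let $u_k$ be the functions given by \eqref{scale} with $M=\omega(y,r)$. They satisfy $\fint_{\p B_s}|u_k|^2\le1$ for $s\le1$. By Lemma \ref{comp}, a subsequence converges in $B_1$ to a critical pair $(u_\infty,0)$ with $u_\infty(0)=0$. For this limit, $\omega(0,1/2)\ge1$ and $\omega(0,s)\le1/s$.

By Lemma \ref{class} and \eqref{freq}, the function $\omega(0,s)$ is nondecreasing. It is therefore equal to $1$ on $[1/2,1)$, and $N=1$ there. So $u_\infty$ is a linear map or a fold with $|a|=|b|$.

For $u_k$, the product in \eqref{acf} is at most $CM^{-4}$, which tends to $0$. Hence no function $\zeta\cdot u_\infty$ changes sign. This excludes nonzero linear maps. It also excludes $a\ne b$, since then $(a-b)\cdot a>0>(a-b)\cdot b$. Thus $u_\infty=\sqrt n\,\xi|x\cdot e|$ for some unit vectors $\xi$ and $e$.

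For $k$ large, Theorem \ref{persist} applies to $2n^{-1/2}u_k(\cdot/2)$ after a rotation. It gives $|u_k|\le2\sqrt n\,s$ on $B_s$ for $s\le1/16$. With \eqref{triv} this proves \eqref{alt2}, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $y\in Z\cap B_2$. Set $r_j=2^{-j}$ and $K_1=\max(2K,\omega(y,1))$, so that $K_1\le C$. Suppose that $\omega(y,r_j)\le K_1$. There are three cases.

\smallskip\noindent{\bf Case 1}: $\omega(y,r_j)<K$. Then $\omega(y,r_{j+1})\le2K\le K_1$ by \eqref{triv}.

\smallskip\noindent{\bf Case 2}: $\omega(y,r_j)\ge K$ and \eqref{alt1} holds. Again $\omega(y,r_{j+1})\le K_1$.

\smallskip\noindent{\bf Case 3}: $\omega(y,r_j)\ge K$ and \eqref{alt2} holds. Then $\omega(y,s)\le CK_1$ for all $s\le r_j$, and we stop.

\smallskip
By induction and \eqref{triv}, $\omega(y,r)\le C$ for all $r\le1$. Since $|u|^2$ is subharmonic, it follows that $|u|\le Cr$ on $B(y,r)$ for $r\le1/2$.

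Now let $x\in B_{1/4}\setminus Z$, and let $s$ be its distance to $Z$. This distance is attained at a point of $B_2$, so $|u|\le Cs$ on $B(x,s)$. For $s\ge1/4$ this is just the bound for $u$ on $B_4$. As $u$ is harmonic in $B(x,s)$, we get $|\nabla u(x)|\le C$. Finally $\nabla u=0$ almost everywhere on $Z$, and the proof is complete.
\end{proof}

\section{Two consequences}

\begin{corollary}
If $(u,\chi)$ is a critical pair, then $\chi\in BV_\loc(\Omega)$, and
\[
|D\chi|(B(x,r))\le Cr^{n-1}\Big(\fint_{B(x,4r)}|\nabla u|^2+\|\chi\|_\infty\Big)
\]
when $\overline B(x,4r)\subset\Omega$. In particular, if $\lambda_+$, $\lambda_-$ and $0$ are distinct, both phases of a critical point of \eqref{J} have locally finite perimeter.
\end{corollary}

\begin{proof}
Let $M=\|\nabla u\|_{L^\infty(B(x,2r))}$, and let $v_\e$ be a mollification of the function $v$ of Lemma \ref{sub}. For $X\in C_c^\infty(B(x,r);\R^n)$, \eqref{inner} gives
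\[
\int\chi\dv X=-2\lim_{\e\to0}\sum_i\int X\cdot\nabla v_\e^i\,\Delta v_\e^i .
\]
Here $|\nabla v_\e^i|\le M$, $\Delta v^i_\e\ge0$, and $\int_{B(x,r)}\Delta v_\e^i\le CMr^{n-1}$. The estimate follows from \eqref{lip}. In the situation of the last statement, $\one_{\{\pm u>0\}}$ is a Lipschitz function of $\chi$.
\end{proof}

Our second consequence uses only Sections 2 and 3. We refer to \cite{DLS} for Sobolev maps $f=[f_1]+[f_2]$ with values in the space $\mathcal A_2(\R^m)$ of unordered pairs. Such a map is \emph{stationary} if the inner and outer variations of its Dirichlet energy vanish. This means that $\int(S(f_1)+S(f_2)):DX=0$ for all test fields $X$, and that
\begin{equation}\label{Qouter}
\sum_{l=1}^2\int Df_l:\big(D_x\psi(x,f_l)+D_y\psi(x,f_l)Df_l\big)=0
\end{equation}
for all smooth maps $\psi(x,y)$ with compact support in $x$, such that $D_y\psi$ and $(|\psi|+|D_x\psi|)/(1+|y|)$ are bounded. Minimizing multivalued maps are H\"older continuous \cite{Al}. For stationary maps, continuity is known when $n=2$ (see \cite{Li} and \cite{HS}); we are not aware of an earlier result in arbitrary dimension and codimension.

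\begin{theorem}
Every stationary $f\in W^{1,2}(\Omega;\mathcal A_2(\R^m))$ is locally H\"older continuous, with an exponent that depends only on $n$ and $m$.
\end{theorem}

\begin{proof}
Taking $\psi$ independent of $y$ in \eqref{Qouter}, we see that $h=(f_1+f_2)/2$ is harmonic. The functions $v^i=|f_1^i-f_2^i|/2$ are single-valued and lie in $W^{1,2}$. Almost everywhere, the $i$-th components of $f_1$ and $f_2$, together with their gradients, are those of $h^i+v^i$ and $h^i-v^i$ in some order. Hence
\[
S(f_1)+S(f_2)=2S(h)+2S(v).
\]
Since $\dv S(h)=0$, the pair $(v,0)$ satisfies \eqref{inner}. Next take $\psi=\varphi(x)y^ie_i$ in \eqref{Qouter}. As $h$ is harmonic, we get $\int\nabla v^i\cdot\nabla(\varphi v^i)=0$. So $(v,0)$ is a subharmonic pair, by Lemma \ref{sub}. Finally $|Df|^2=2|\nabla h|^2+2|\nabla v|^2$, and we conclude with \eqref{morrey} and Morrey's lemma, applied to the distance from $f$ to an arbitrary point of $\mathcal A_2(\R^m)$.
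\end{proof}

\medskip
Theorem \ref{main} gives the optimal regularity of $u$ for the constant weights in \eqref{J}. We have not treated variable weights, and we have not shown that the topological free boundary of a two-phase critical point is rectifiable, as it is in the one-phase case. The argument for two-valued maps relies on the subharmonicity of $|f_1^i-f_2^i|$, and does not cover three or more values.

\end{document}
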